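\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[margin=24mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{leftmargin=*,label=\textup{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\h}{\mathfrak{h}}\newcommand{\m}{\mathfrak{m}}\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}\newcommand{\z}{\mathfrak{z}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\U}{\mathcal{U}}\newcommand{\A}{\mathcal{A}}\newcommand{\R}{\mathcal{R}}\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathsf{V}}\newcommand{\K}{\mathsf{K}}\newcommand{\mS}{\mathsf{S}}\newcommand{\mT}{\mathsf{T}}
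\newcommand{\cw}{P^{\vee}}\newcommand{\ii}{\mathrm{i}}\newcommand{\ee}{\mathrm{e}}\newcommand{\dd}{\mathrm{d}}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\SL}{\mathrm{SL}_2(\ZZ)}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Sol}{Sol}

\begin{document}

\title{Modularity of admissible-level affine minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be any simple Lie algebra and $k$ any nonintegral admissible level. The first part of this work classifies the traces on the weight category of $L_k(\g)$ that depend polynomially on the weight. They are the residues of the Kac--Wakimoto one-point functions, and we find all relations among these residues. At generic weights, they account for every trace of positive energy.

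The second part shows that these traces supply the standard characters predicted by the standard module formalism. They are linearly independent distributions, they carry a unitary representation of $\SL$ with an explicit S-matrix, and the character of every irreducible weight module has a canonical expansion in them. We make the result explicit for $\fsl_3$, where modularity was open for all denominators greater than $2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Kac and Wakimoto \cite{KW88,KW89} discovered that the highest-weight characters of the simple affine vertex operator algebra $L_k(\g)$ span a representation of $\SL$ when $k$ is admissible. If $k$ is not an integer, this is a statement about meromorphic continuations, and these confuse inequivalent modules \cite{Rid}. One symptom is that Verlinde's formula returns negative numbers \cite{KS}.

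The remedy proposed by the standard module formalism \cite{CRlog,RW} is to admit all weight modules and to regard their characters as distributions. It predicts a family of \emph{standard characters}, labelled by a spectral flow index and a continuous weight, with three properties. They are linearly independent, they carry a unitary representation of $\SL$, and all other characters are infinite linear combinations of them. Creutzig and Ridout worked this out for $\fsl_2$ \cite{CR}. Kawasetsu, Ridout and Wood \cite{KRW} reached rank $2$ with $L_{-3/2}(\fsl_3)$, and Fasquel, Raymond and Ridout \cite{FRR} treated the $\fsl_3$ levels with denominator $2$.

Three obstacles have stood in the way of a general theory. First, relaxed characters are usually linearly dependent \cite[\S5.1]{KRW}, so one has to compute with one-point functions. Second, the calculations assume a scaling law for delta functions of a complex argument, whose justification is left open in \cite[\S5.3]{KRW}. Third, there are too few candidates for the standard modules. Outside types $A$ and $C$, the Lie algebra $\g$ has no irreducible dense modules with finite-dimensional weight spaces \cite{Mat}. As we shall see, even $\fsl_3$ does not have enough of them once the denominator exceeds $2$.

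The highest-weight theory is further advanced. Arakawa and van Ekeren \cite{AvE1} lifted the Kac--Wakimoto transformations to one-point functions. With Li \cite{AvEL}, they recently proved that these functions span the genus-one conformal blocks away from their poles, and asked how this relates to distributional characters.

\subsection{Results and outlook}

We establish the three predicted properties for every simple $\g$ and every nonintegral admissible $k$. The idea is to look for standard \emph{traces} rather than standard modules. Mathieu's coherent families \cite{Mat} are characterised by traces that depend polynomially on the weight. Keeping these traces and forgetting the modules leads to the notion of a \emph{coherent trace}. These have a type $(x,y)$, where $x$ records a periodic factor and $y$ the choice of energy grading.

Our first main result (Theorem~\ref{thm:class}) determines the space $\R_{x,y}$ of coherent traces. Let $\A$ be the span of the meromorphic highest-weight one-point functions and let $H_{x,y}$ be the top homology of the complement of their polar hyperplanes near $x+\tau y$. Then taking residues gives
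\[
\R_{x,y}\cong (H_{x,y}\otimes\A)\Big/\sum_\alpha H_{x,y}^\alpha\otimes\A^\alpha .
\]
The relations say only that a function which is even about a hyperplane has no residue along it. Moreover, every positive trace at a generic weight comes from coherent ones, so there is no freedom in the choice of standard characters. We also obtain contour integral formulae for the one-point functions of all irreducible weight modules.

Our second main result is modularity. The standard characters $\sigma^\xi\ch[R,\mu]$, where $R$ is a coherent trace, are distributions on an explicit space of test functions. They transform (Theorem~\ref{thm:mod}) by the kernel
\[
\ee^{-2\pi\ii\left(k\kappa(\xi,\xi')+\mu(\xi')+\mu'(\xi)\right)}
\]
times a finite unitary matrix induced by that of Kac and Wakimoto. Every irreducible weight module, whether of positive energy or not, has a character that expands in the standard ones, and its S-transform has a rational kernel (Theorem~\ref{thm:res} and Corollary~\ref{cor:atyp}). For $\fsl_3$ at level $-3+\frac uv$, there are exactly $\frac16(u-1)(u-2)(v-1)(2v-1)$ standard families up to spectral flow, and all are needed (Corollary~\ref{cor:sl3}).

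Several ideas are borrowed. That delta functions arise from different expansions of one meromorphic character goes back to \cite{Rid,CR}, and Kawasetsu \cite{Kaw} obtained relaxed characters from highest-weight ones. Our residues are of Jeffrey--Kirwan type \cite{BV}. The $D$-module of graded traces, with the bound on its rank, is taken from Kamnitzer, McBreen and Proudfoot \cite{KMP}. Its link with Springer theory is due to Hotta and Kashiwara \cite{HK}, in the form given by Ginzburg \cite{Gin}. Lemma~\ref{lem:cycles} is a variant of a vanishing theorem for elliptic arrangements \cite{LV}. The main new step is a purity argument (Lemma~\ref{lem:top}) showing that residues give all coherent traces.

We do not address the Verlinde formula. In general, a standard character is a trace on the mode algebra and not the character of a module with finite-dimensional weight spaces, so it is not clear what fusion should mean for it.

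\subsection{Outline}

Section~\ref{sec:traces} introduces traces and recalls the highest-weight theory. Coherent traces are classified for finite-dimensional Lie algebras in Section~\ref{sec:fin} and for $L_k(\g)$ in Section~\ref{sec:aff}. Modularity is proved in Section~\ref{sec:mod} and specialised to $\fsl_3$ in Section~\ref{sec:sl3}.

\section{Traces and their characters}\label{sec:traces}

In this section, we fix conventions, define coherent traces and collect the known results about highest-weight modules that we need.

\subsection{The mode algebra}

Let $\g$ be simple of rank $r$, with Cartan subalgebra $\h$, roots $\Phi$, root lattice $Q$ and coweight lattice $\cw$. The invariant form $\kappa$ is normalised so that long roots have square length $2$, and $\xi^*=\kappa(\xi,-)$. Fix an admissible level $k\notin\ZZ$ and put $\V=L_k(\g)$, of central charge $c$. The weight-zero subalgebra $\V^0$ is the tensor product of the Heisenberg algebra of $\h$ and its commutant $\K$.

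Let $U$ be the enveloping algebra of $\widehat\g$ at level $k$. Let $U^{\beta,n}$ be the subspace that raises weights by $\beta\in Q$ and conformal weights by $n\in\ZZ$. Complete each $U^{\beta,n}$ with respect to the left ideals generated by the modes $X_j$, $j\ge N$. Then factor out the closed ideal generated by the modes of the maximal ideal of the universal affine vertex algebra. The result is the mode algebra $\U=\bigoplus\U^{\beta,n}$ of $\V$. We write $U^0=U^{0,0}$ and $\U^0=\U^{0,0}$. The latter contains the zero mode $o(a)$ of each $a\in\V^0$.

A \emph{weight module} is a $\V$-module that is a direct sum of finite-dimensional spaces $M_{\mu,\Delta}$ on which $h_0=\mu(h)$, for $h\in\h$, and $L_0-\Delta$ is nilpotent. No lower bound on $\Delta$ is imposed.

Each $y\in\h_\QQ$ defines a grading in which $(\mu,\Delta)$ has \emph{energy} $\Delta+\mu(y)$ and $U^{\beta,n}$ has \emph{degree} $n+\beta(y)$. Put $\Phi_y=\{\alpha\in\Phi:\alpha(y)\in\ZZ\}$. The degree-zero modes $h_0+k\kappa(y,h)$ and $e^\alpha_{\alpha(y)}$, $\alpha\in\Phi_y$, span a reductive Lie algebra $\m$ with root system $\Phi_y$. Its weights differ from $\mu$ by the constant $ky^*$, a shift that we mostly leave implicit. Let $\s=[\m,\m]$ and write $\h=\ft\oplus\z$, where $\ft$ is spanned by the coroots of $\Phi_y$ and $\z$ is the common kernel of $\Phi_y$. A \emph{layer} is the set of all $(\mu,\Delta)$ with a given energy and a given restriction $\mu|_\z$. It is an affine space over $\ft^*$.

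\subsection{Coherent traces}

A \emph{trace} is a family $t=(t_{\mu,\Delta})$ of continuous linear functionals on $\U^0$, indexed by $\h^*\times\CC$, such that:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $t_{\mu,\Delta}(bb')=t_{\mu-\beta,\Delta-n}(b'b)$ for $b\in\U^{\beta,n}$ and $b'\in\U^{-\beta,-n}$.
\item $t_{\mu,\Delta}$ vanishes on $(h_0-\mu(h))\U^0$, for $h\in\h$, and on $(L_0-\Delta)^N\U^0$, for some $N$.
\end{enumerate}
A weight module $M$ gives the trace $t_M$ with $(t_M)_{\mu,\Delta}(w)=\tr_{M_{\mu,\Delta}}w$. The \emph{restriction} of a trace to a coset $[\mu]\in\h^*/Q$ is obtained by setting it to zero at all other weights. It is again a trace.

Let $m$ be the order of $y$ modulo $\cw$. We call $t$ \emph{$y$-positive} if the energies of its support lie in finitely many sets $D+\frac1m\ZZ_{\ge0}$. On a given layer, such a trace vanishes on the closed left ideal generated by all sufficiently high modes. Every $w\in\U^0$ may then be replaced there by an element of $U^0$.

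For $x,y\in\h_\QQ$, a trace is \emph{coherent of type $(x,y)$} if it is $y$-positive and, on each layer and for each $w$, the function $\ee^{2\pi\ii\mu(x)}t_{\mu,\Delta}(w)$ is a polynomial in $\mu$. These traces form a vector space $\R_{x,y}$.

The \emph{character} of $t$ is the family of series
\begin{equation}
Z_t(a;\mu,\tau)=\sum_\Delta t_{\mu,\Delta}(o(a))\,q^{\Delta-c/24},\qquad a\in\K,\ \mu\in\h^*,\ q=\ee^{2\pi\ii\tau}.
\end{equation}
Thus, $Z_M=Z_{t_M}$ lists the coefficients of $\ee^{2\pi\ii\mu(\zeta)}$ in the one-point function $\tr_Mo(a)\ee^{2\pi\ii\zeta_0}q^{L_0-c/24}$. The usual character is the case $a=1$.

\begin{lemma}\label{lem:det}
A finite sum $t$ of positive traces, for possibly different $y$, vanishes if $Z_t=0$.
\end{lemma}

\begin{proof}
The $o(a)$ with $a\in\V^0$ span a dense subspace of $\U^0$. Indeed, the quotients of $\U$ by its defining open left ideals are cyclic $\V$-modules, so they are spanned by single modes acting on the generator \cite[Prop.~4.5.6]{LL}. Each such $o(a)$ is a convergent sum of terms $pa'_j$, where $p$ is a monomial in Heisenberg modes and $a'\in\K$. Fix $\mu$ and put $f(w)=\sum_\Delta t_{\mu,\Delta}(w)q^\Delta$. The exponents are bounded below and (T1) gives $(1-q^j)f(h_jw)=f([h_j,w])$. By induction on the length of $p$, and (T2), each $f(pa'_j)$ is a multiple of $f(o(a'))=0$.
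\end{proof}

\subsection{Highest-weight modules}\label{sec:hw}

An \emph{alcove} $C$ is a component of the complement in $\h_\RR$ of the hyperplanes $\alpha(y)\in\ZZ$. For $y\in C$, the modes of negative degree span the nilradical of a Borel subalgebra of $\widehat\g$. The affine Weyl group permutes these Borel subalgebras transitively.

The irreducible highest-weight $\V$-modules, for the standard Borel subalgebra, are the $L(\lambda)$ with $\lambda$ in the finite set of principal or coprincipal admissible weights \cite{Ara}. These weights are real and regular. The Zhu algebra of $\V$ is the product of the corresponding primitive quotients of $U(\g)$ \cite[Thm.~3.4]{AvE2}. Its central characters are regular, so the Harish-Chandra isomorphism has the following consequence.
\begin{enumerate}[label=\textup{(SS)}]
\item In any $\V$-module, $\h$ acts semisimply on the vectors killed by the nilradical of an alcove $C$. The weights that occur are highest weights of irreducible highest-weight $\V$-modules for $C$.
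\end{enumerate}

Let $L$ be such a module and put $F_L(w;\zeta,\tau)=\tr_Lw\,\ee^{2\pi\ii\zeta_0}q^{L_0-c/24}$. This converges for $\zeta\in\h_\RR+\tau C$. The Kac--Wakimoto formula \cite{KW88} expresses $\chi_\lambda=F_{L(\lambda)}(1)$ as the alternating sum of $\ee^{w(\lambda+\widehat\rho)}$ over the integral Weyl group of $\lambda$, divided by the affine Weyl denominator. Hence, $\chi_\lambda$ is meromorphic, with at most simple poles on the \emph{walls} $\alpha(\zeta)=j+n\tau$, where $\alpha\in\Phi$ and $j,n\in\ZZ$.

For a mode $X\in U^{\beta,n}$ with $(\beta,n)\ne(0,0)$, cyclicity of the trace gives
\begin{equation}\label{eq:rec}
F_L(Xw)=\frac{F_L([X,w])}{1-\ee^{-2\pi\ii(\beta(\zeta)+n\tau)}},\qquad\text{while}\qquad F_L(h_0w)=\frac1{2\pi\ii}\partial_hF_L(w).
\end{equation}
So for $w\in U^0$, the function $F_L(w)$ is obtained from $F_L(1)$ by a differential operator that is independent of $L$ and $C$ and has poles only on walls. Zhu's recursion \cite{Zhu}, in its form with twisted Eisenstein series \cite{MTZ}, gives the same conclusion for $w=o(a)$. We regard $F_L$ as meromorphic from now on. Let $\A$ be the vector space with basis $F_\lambda=F_{L(\lambda)}$.

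By the Kac--Wakimoto formula, a simple affine reflection $s_i$ fixes $\chi_\lambda$ if $\alpha_i$ is integral for $\lambda$, and sends it to $-\chi_{s_i\cdot\lambda}$ otherwise. Diagram automorphisms permute the $\chi_\lambda$. The extended affine Weyl group therefore acts on $\A$ by signed permutations. In particular, the $F_L$ of any one alcove form the same basis of $\A$, up to signs.

Translations, spectral flows and modular transformations act on functions $\Theta(a;\zeta,\tau)$, $a\in\K$, by
\begin{equation}\label{eq:ops}
\begin{aligned}
\theta^\xi\Theta&=\Theta(a;\zeta-\xi,\tau),&
\sigma^\xi\Theta&=\ee^{2\pi\ii k(\kappa(\zeta,\xi)+\tau\kappa(\xi,\xi)/2)}\,\Theta(a;\zeta+\tau\xi,\tau),\\
\Theta|\mT&=\Theta(a;\zeta,\tau+1),&
\Theta|\mS&=\ee^{-\pi\ii k\kappa(\zeta,\zeta)/\tau}\,\Theta(\tau^{-L_{[0]}}a;\zeta/\tau,-1/\tau).
\end{aligned}
\end{equation}
Here, $\xi\in\cw$ and $L_{[0]}$ is Zhu's grading operator. Identify $F\in\A$ with $a\mapsto F(o(a))$. Then $\A$ is stable under $\mS$ and $\mT$, with
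\begin{equation}\label{eq:KW}
F_\lambda|\mS=\sum_{\lambda'}S^{\mathrm{KW}}_{\lambda\lambda'}F_{\lambda'},
\end{equation}
by \cite[Thm.~1.2]{AvE1}. The matrix $S^{\mathrm{KW}}$ is given explicitly in \cite{KW89} for principal levels and in \cite{AvE1} for coprincipal ones. All four operators are unitary on $\A$ if the $F_\lambda$ are declared orthonormal. For $\mS$ and $\mT$, this is because the numerators of the $\chi_\lambda$ are signed sums of equally many theta functions, with disjoint supports.

\section{Coherent traces for finite-dimensional Lie algebras}\label{sec:fin}

This section proves the finite-dimensional statement on which the classification rests. For the Riemann--Hilbert correspondence and Springer sheaves, see \cite{HTT}. For hyperplane arrangements, see \cite{OT}.

\subsection{Residues}\label{sec:finres}

Let $\s$ be semisimple, with Cartan subalgebra $\ft$ of dimension $\ell$, weight lattice $P_\s$ and positive nilradical $\mathfrak n$. Let $A=U(\s)/J$ be a quotient algebra, with weight spaces $A^\beta$. The algebra $B=A^0/(A^0\cap A\mathfrak n)$ is a quotient of $S(\ft)$. Its points are the highest weights of the irreducible highest-weight $A$-modules. We assume that:
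\begin{enumerate}[label=\textup{(H)}]
\item $B$ is finite-dimensional and reduced, and its points are regular for the shifted Weyl group action.
\end{enumerate}
For these modules $L$, the functions $f_L(w;\zeta)=\tr_Lw\,\ee^{2\pi\ii\zeta}$, $w\in A^0$, continue meromorphically to $\ft$ with poles on the hyperplanes $\alpha(\zeta)\in\ZZ$. They span a space $E$ of dimension $\dim B$.

Fix $x\in\ft$ and consider the hyperplanes $\ker\alpha$ with $\alpha(x)\in\ZZ$. For an intersection $Z$ of some of them (a \emph{flat}), let $Z^\reg$ be the complement in $Z$ of all smaller flats. Put $H_x=H_\ell(\ft^\reg;\CC)$. This vanishes unless $0$ is a flat. Let $H_x^\alpha\subseteq H_x$ be spanned by the tubes over $(\ell-1)$-cycles in $(\ker\alpha)^\reg$. Let $E^\alpha$ consist of the $f\in E$ for which $f(1)$ is invariant under reflection in $x+\ker\alpha$. For this, or any other, space $E$ with subspaces $E^\alpha$, we write
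\begin{equation}
H_x\boxtimes E=(H_x\otimes E)\Big/\sum_\alpha H_x^\alpha\otimes E^\alpha .
\end{equation}

A \emph{trace on $A$} is a family of functionals $p_\mu$ on $A^0$, $\mu\in\ft^*$, with $p_\mu(hw)=\mu(h)p_\mu(w)$ and $p_\mu(bb')=p_{\mu-\beta}(b'b)$ for $b\in A^\beta$ and $b'\in A^{-\beta}$. Let $\Tr_x(A)$ be the space of traces whose values are $\ee^{-2\pi\ii\mu(x)}$ times a polynomial in $\mu$. For $f\in E$ and a small cycle $\gamma\in H_x$, the \emph{residue}
\begin{equation}\label{eq:finres}
p_\mu(w)=\int_{x+\gamma}f(w;\zeta)\,\ee^{-2\pi\ii\mu(\zeta)}\,\dd\zeta
\end{equation}
belongs to $\Tr_x(A)$. The trace identities follow from cyclicity and integration by parts. Polynomiality holds because only the terms homogeneous of degree $-\ell$ in $\zeta-x$ survive the integration.

We call a weight \emph{generic} if it avoids a suitable finite union of sets $\{\mu:\mu(\xi)\in e+\ZZ\}$, where $\xi$ is a nonzero coweight and $e\in\CC$.

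\begin{theorem}\label{thm:fin}
Assume \textup{(H)}.
\begin{enumerate}
\item The residues span $\Tr_x(A)$, and $\dim\Tr_x(A)=\dim H_x\boxtimes E$.
\item For generic $\mu$, every trace supported on $\mu+P_\s$ is a finite sum of restrictions of elements of the $\Tr_x(A)$, $x\in\ft_\QQ$.
\end{enumerate}
\end{theorem}

\subsection{Springer sheaves on a Cartan subalgebra}

Let $\mathfrak l\subseteq\s$ be the reductive subalgebra containing $\ft$ whose roots are those with $\alpha(x)\in\ZZ$. Any representation $E$ of its Weyl group gives a local system on the regular semisimple elements of $\mathfrak l$. Take its intersection cohomology complex, placed generically in degree $0$, and let $\F_E$ be the restriction of this complex to $\ft$. Write $E^\alpha$ for the invariants of the reflection $s_\alpha$.

\begin{lemma}\label{lem:top}
\leavevmode
\begin{enumerate}
\item The map $H^\ell_c(\ft^\reg)\otimes E\to H^\ell_c(\ft,\F_E)$ is surjective and its image is isomorphic to $H_x\boxtimes E$.
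\item The perverse composition factors of $\F_E$ are shifted constant sheaves on flats. The multiplicity of the skyscraper at $0$ in ${}^pH^\ell(\F_E)$ is $\dim H^\ell_c(\ft,\F_E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\mathcal H^0\F_E$ is the subsheaf of the constant sheaf $E$ whose stalk at $\zeta$ consists of the invariants of the stabiliser of $\zeta$. Its connecting homomorphism gives a complex
\begin{equation}\label{eq:seq}
\bigoplus_\alpha H_c^{\ell-1}\bigl((\ker\alpha)^\reg\bigr)\otimes E^\alpha\longrightarrow H^\ell_c(\ft^\reg)\otimes E\longrightarrow H^\ell_c(\ft,\F_E)\longrightarrow0,
\end{equation}
in which the first arrow is Poincar\'e dual to taking tubes. So (i) follows if \eqref{eq:seq} is exact. This is an additive condition on $E$, so we may take $E$ to be the regular representation. As the Grothendieck--Springer map is small, we then have $\F_E=R\pi_*\CC$, where
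\[
\pi\colon\widetilde\ft=\{(\zeta,\mathfrak b)\in\ft\times\mathcal B:\zeta\in\mathfrak b\}\longrightarrow\ft
\]
and $\mathcal B$ is the flag variety of $\mathfrak l$. We compute $H^\ell_c(\widetilde\ft)$ using each projection in turn.

The fibre of $\widetilde\ft$ over $\mathfrak b$ is the flat $\ft\cap\mathfrak b$. This is the Lie algebra of the stabiliser of $\mathfrak b$ in the maximal torus. Let $\mathcal B_0$ be the open set where it is zero. By noetherian induction, $\mathcal B_0$ and its complement may be stratified by torus-stable varieties $Y\cong(\CC^\times)^{\ell-j}\times Y'$ on which the stabiliser is constant, of dimension $j$. The part of $\widetilde\ft$ over $Y$ is $Y\times\CC^j$. Its compactly supported cohomology vanishes below degree $(\ell-j)+2j=\ell+j$. For $j=0$, the group in degree $\ell$ is $H^\ell_c((\CC^\times)^\ell)\otimes H^0_c(Y')$, of Hodge weight $0$. Hence,
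\begin{equation}\label{eq:pure}
H^\ell_c(\mathcal B_0)\xrightarrow{\ \sim\ }H^\ell_c(\widetilde\ft)\quad\text{and this group is pure of weight }0.
\end{equation}

On the other hand, $\pi^{-1}(Z^\reg)=Z^\reg\times\mathcal B^Z$ for every flat $Z$, with $\mathcal B^Z$ smooth and projective. By Brieskorn's theorem, $H^i_c(Z^\reg)$ vanishes for $i<\dim Z$ and is pure of weight $2(i-\dim Z)$. Consider the spectral sequence of this stratification. The weight-$0$ part of its first page consists of the groups $H_c^{\dim Z}(Z^\reg)\otimes H^0(\mathcal B^Z)$, in total degree $\dim Z$. So the weight-$0$ part of $H^\ell_c(\widetilde\ft)$ is the cokernel of the first arrow of \eqref{eq:seq}. Together with \eqref{eq:pure}, this proves (i).

The cohomology sheaves of $R\pi_*\CC$ are constant on each $Z^\reg$. It therefore lies in the triangulated category generated by the constant sheaves on flats, which gives the first claim of (ii). Choose a linear form $\psi$ that is nonzero on every nonzero flat and let $\Pi=\{\operatorname{Re}\psi\le0\}$. Closed half-spaces have no compactly supported cohomology, so $R\Gamma_c(\Pi,-)$ kills all composition factors except the skyscraper. The required multiplicity is thus $\dim H^\ell_c(\Pi,\F_E)$. It remains to show that restriction $H^\ell_c(\ft,\F_E)\to H^\ell_c(\Pi,\F_E)$ is bijective, and we may again take $E$ regular. Over a stratum with $j>0$, the fibres of $\pi^{-1}(\Pi)$ are closed half-spaces. So $H^\ell_c(\pi^{-1}(\Pi))=H^\ell_c(\mathcal B_0)$, and \eqref{eq:pure} applies.
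\end{proof}

\subsection{Proof of Theorem \ref{thm:fin}}

Let $G$ be the simply connected group of $\s$. Let $T$ be its maximal torus, covered by $\zeta\mapsto\exp(2\pi\ii\zeta)$. Regard $U(\s)$ as the left-invariant differential operators and put
\[
\mathscr N=D_G\big/(D_G\ad\s+D_GJ),\qquad\mathscr M=\mathcal O_T\otimes_{\mathcal O_G}\mathscr N.
\]
At $g\in G$, the vector field $\ad X$ is $\pm(X-\operatorname{Ad}_{g^{-1}}X)$. It follows that $\mathscr M$ is the quotient of $\mathcal O_T\otimes A^0$ by the relations $bb'=\ee^\beta b'b$. A $D_T$-homomorphism out of $\mathscr M$ is therefore a linear map $f$ on $A^0$ with $f(hw)=h\cdot f(w)$ and $f(bb')=\ee^\beta f(b'b)$. In particular, the elements of $E$ are solutions of $\mathscr M$.

Let $D_T$ act on functions of $\mu$, with $h$ multiplying by $\mu(h)$ and $\ee^\beta$ shifting $\mu$ to $\mu-\beta$. Homomorphisms from $\mathscr M$ to such functions are the traces on $A$. The functions $\ee^{-2\pi\ii\mu(x)}\CC[\mu]$ form the delta-function module $\delta_x$, so $\Tr_x(A)=\Hom(\mathscr M,\delta_x)$.

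\emph{Step 1: $E$ contains all generic solutions.} By (H) and Duflo's theorem, $A$ has finitely many primitive ideals. Their intersection is nilpotent. So $J$ contains an ideal $I$ of finite codimension in the centre, supported at regular central characters.

Let $\mathcal O$ be the local ring of $\CC[\ee^{-\alpha_1},\dots,\ee^{-\alpha_\ell}]$ at the origin. Let $\mathscr M^+$ be the quotient of $\mathcal O\otimes A^0$ by the relations $b'b=\ee^{-\beta}bb'$, with $\beta$ a nonzero sum of positive roots. As in \eqref{eq:rec}, a monomial containing a root vector reduces in $\mathscr M^+$ to terms of lower degree. The symbols of $I$ generate an ideal of finite codimension in $S(\ft)$, so $\mathscr M^+$ is finitely generated. Its fibre at the origin is $B$. By Nakayama's lemma, the generic rank of $\mathscr M$ is at most $\dim B=\dim E$.

\emph{Step 2: $\mathscr N$ is a minimal extension.} Let $\chi$ be a regular central character. The module $D_G/(D_G\ad\s+D_G\ker\chi)$ is the direct image, under the Grothendieck--Springer map, of a regular connection of rank $1$ \cite[Cor.~1.7]{Gin}. It is thus regular holonomic and, by smallness, all its composition factors have full support. Filtering the centre modulo $I$ gives a finite filtration of $\mathscr N$ by quotients of such modules. So $\mathscr N$ has the same two properties. It is therefore the minimal extension of its restriction to the regular semisimple locus, where it is a flat connection.

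\emph{Step 3: local structure.} The map $X\mapsto\exp(2\pi\ii x)\exp(2\pi\ii X)$, for $X$ near $0$ in $\mathfrak l$, is transverse to the conjugacy classes. The solutions of $\mathscr N$ on the regular semisimple locus are locally invariant under conjugation. By Step~1, they restrict on $\ft$ to the single-valued functions $f(1)$, $f\in E$. On the slice, they therefore form the local system attached to $E$, with the Weyl group of $\mathfrak l$ acting by reflections about $x$. By Step~2, the solution complex $\Sol(\mathscr N)$ restricts on the slice to the corresponding intersection cohomology complex. So $\Sol(\mathscr N)|_T\cong\F_E$ near $x$.

\emph{Step 4: proof of \textup{(i)}.} Let $\mathscr K$ be the derived pullback of $\mathscr N$ to $T$. It lives in degrees $\le0$, with $H^0(\mathscr K)=\mathscr M$ and $\Sol(\mathscr K)=\Sol(\mathscr N)|_T$. Since $\Sol(\delta_x)=\CC_x[-\ell]$ and $\F_E$ is conic,
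\[
\Tr_x(A)=\Hom(\mathscr K,\delta_x)=H^\ell_{\{0\}}(\ft,\F_E)=H^\ell_c(\ft,\F_E).
\]
Inverting the Weyl denominator in $\mathscr K$ corresponds to extending $\F_E|_{\ft^\reg}$ by zero. So the homomorphisms from the localised module to $\delta_x$ form the space $H^\ell_c(\ft^\reg)\otimes E$. By Lemma~\ref{lem:top}(i), every element of $\Tr_x(A)$ is induced by one of them.

Near $x$, the localised module is $E^*$ tensored with the functions having poles on the arrangement. The residues \eqref{eq:finres} therefore map $H_x\otimes E$ to its homomorphisms into $\delta_x$. This map is injective, because logarithmic forms span the cohomology of $\ft^\reg$, and hence bijective by dimension. This proves (i).

\emph{Step 5: proof of \textup{(ii)}.} Near $x$, the module $\mathscr M$ corresponds to ${}^pH^\ell(\F_E)$. By Lemma~\ref{lem:top}(ii), $\delta_x$ occurs in $\mathscr M$ with multiplicity $\dim\Tr_x(A)$, which vanishes unless $x$ is rational. Every other composition factor is the direct image of a regular connection of rank $1$ on a coset of a subtorus of positive dimension. Such a factor is generated by an eigenvector of a nonzero cocharacter. For generic $\mu$, it thus has no nonzero map to the functions on $\mu+P_\s$, whereas $\delta_x$ has one, unique up to scale.

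By left exactness, the traces supported on $\mu+P_\s$ have dimension at most $\sum_x\dim\Tr_x(A)$, the sum being over the points of $T$. The restrictions of the $\Tr_x(A)$ are linearly independent, so they attain this bound. \qed

\section{Coherent traces for admissible-level minimal models}\label{sec:aff}

We now lift Theorem~\ref{thm:fin} to $\V$ and relate the result to irreducible weight modules.

\subsection{Residues of one-point functions}

Fix $x,y\in\h_\QQ$ and an alcove $C$ whose closure contains $y$. Let $L$ be an irreducible highest-weight $\V$-module for $C$. Multiply $F_L(w;\tau y+\zeta,\tau)$ by a large power of $\prod_{\alpha\in\Phi_y}(1-\ee^{2\pi\ii\alpha(\zeta)})$. The result is holomorphic for $|\operatorname{Im}\zeta|<\varepsilon\operatorname{Im}\tau$, with $\varepsilon$ small, and changes by a constant factor under $\tau\mapsto\tau+m$. Its Fourier series in $\tau$ gives a locally uniformly convergent expansion
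\begin{equation}\label{eq:exp}
F_L(w;\tau y+\zeta,\tau)=\sum_\varpi q^{D(\varpi)-c/24}f_L^\varpi(w;\zeta).
\end{equation}
Here, $\varpi$ runs over layers, $D(\varpi)$ is the energy, and $f^\varpi_L(w;\zeta)$ is the meromorphic continuation of the trace of $w\ee^{2\pi\ii\zeta_0}$ over the layer $\varpi$ of $L$. By linearity, we obtain $f^\varpi$ for every $F\in\A$.

Put $\Phi_{x,y}=\Phi_x\cap\Phi_y$. Let $H_{x,y}$ and $H^\alpha_{x,y}$ be the groups of Section~\ref{sec:finres} for the arrangement that $\Phi_{x,y}$ defines in $\ft$. For $\gamma\in H_{x,y}$ and $F\in\A$, define $t=\Res_{x,y}(\gamma\otimes F)$ by
\begin{equation}\label{eq:res}
t_{\mu,\Delta}(w)=\int_{x+\gamma}f^\varpi(w;\zeta)\,\ee^{-2\pi\ii\mu(\zeta)}\,\dd\zeta,\qquad(\mu,\Delta)\in\varpi.
\end{equation}
As for \eqref{eq:finres}, this is a coherent trace of type $(x,y)$.

For $\alpha\in\Phi_{x,y}$, let $\A^\alpha$ consist of the $F\in\A$ for which
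\[
\phi F(1),\qquad\phi=\ee^{\pi\ii k\alpha(y)\kappa(\alpha^\vee,\zeta)},
\]
is even under orthogonal reflection in the wall $\alpha(\zeta)=\alpha(x+\tau y)$. The factor $\phi$ accounts for the shift $ky^*$.

\begin{lemma}\label{lem:even}
If $F\in\A^\alpha$, then no $F(w)$, $w\in U^0$, has a pole along this wall. Hence, $\Res_{x,y}$ vanishes on $H^\alpha_{x,y}\otimes\A^\alpha$.
\end{lemma}

\begin{proof}
Work near a generic point of the wall. Let $e,h,f\in\m$ be the $\fsl_2$-triple of $\alpha$ and put $\Omega=\frac12h^2-h+2ef$. For every nonzero-weight mode other than $e$ and $f$, the factor in \eqref{eq:rec} is holomorphic here. By induction on the degree of $w$, it thus suffices to treat $G_j=\phi F(\Omega^j)$. Put $\partial=\frac1{2\pi\ii}\partial_{\alpha^\vee}$ and $z=\ee^{2\pi\ii\alpha(\zeta-\tau y)}$. Then \eqref{eq:rec} gives
\[
G_{j+1}=\Bigl(\frac12\partial^2+\frac{z+1}{z-1}\,\partial\Bigr)G_j.
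\]
Now $G_0$ is even and has at most a simple pole, so it is holomorphic. The displayed operator preserves even holomorphic functions. Finally, a holomorphic form has integral zero over a tube around the wall.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:class}
Let $\g$ be simple and $k$ nonintegral admissible.
\begin{enumerate}
\item For all $x,y\in\h_\QQ$, the map $\Res_{x,y}$ induces an isomorphism $H_{x,y}\boxtimes\A\cong\R_{x,y}$. In particular, $\R_{x,y}$ is finite-dimensional.
\item Given $y$, let $[\mu]\in\h^*/Q$ be generic. Every $y$-positive trace supported on $[\mu]$ is a finite sum of restrictions of coherent traces of types $(x,y)$ for which $\Phi_{x,y}$ spans $\h^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a layer $\varpi$, let $\A_\varpi$ be spanned by the $F_L$ whose highest weights, for $C$, lie in $\varpi$. A simple reflection fixing $y$ sends $F_L$ to $\pm F_{L'}$, where the two highest weights differ by a complex multiple of a root of $\m$. The translations $\theta^\xi$ are diagonal in this basis. So the reflections defining the $\A^\alpha$ preserve each $\A_\varpi$, and
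\[
H_{x,y}\boxtimes\A=\bigoplus_\varpi H_{x,y}\boxtimes\A_\varpi.
\]

Let $A_y$ be the quotient of the degree-zero part of $\U$ by the closed span of the products $bb'$ with $b'$ of negative degree. By the Poincar\'e--Birkhoff--Witt theorem, this Zhu algebra is a quotient of $U(\m)$. Inducing shows that every $A_y$-module is the lowest-degree subspace of a $\V$-module. Apply this to $A_y/A_y\mathfrak n$, where $\mathfrak n\subset\m$ is determined by $C$. By (SS), the algebra $B$ of $A_y$ is reduced and its points are the highest weights of the modules $L$. These are regular. As in Step~1 above, the centre of $A_y$ has finite spectrum.

Now $L_0+y_0$ and $\z$ are central in $A_y$. Let $A_\varpi$ be the largest quotient on which $\z$ acts as prescribed by $\varpi$ and $L_0+y_0-D(\varpi)$ is nilpotent. It is a quotient of $U(\s)$ satisfying (H), and it is nonzero for only finitely many $\varpi$. The map $F\mapsto f^\varpi$ identifies $\A_\varpi$ with its space $E$, and $\A_\varpi\cap\A^\alpha$ with $E^\alpha$.

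Let $t$ be $y$-positive. Among the layers meeting its support, choose one, $\varpi$, whose energy has minimal real part. By (T1) and (T2), $t|_\varpi$ factors through $A_\varpi^0$ and is a trace on $A_\varpi$. We call it the leading term. If $t$ is coherent, the leading term lies in $\Tr_x(A_\varpi)$.

A residue from $H_{x,y}\otimes\A_\varpi$ is supported on $\varpi$ and on layers of strictly higher energy. Its restriction to $\varpi$ is \eqref{eq:finres}. By Lemma~\ref{lem:even}, we get a map
\[
H_{x,y}\boxtimes\A_\varpi\longrightarrow\Tr_x(A_\varpi).
\]
By Theorem~\ref{thm:fin}(i), this is a surjection between spaces of equal dimension, hence a bijection. Injectivity in (i) follows by triangularity. For surjectivity, subtract from $t$ a residue with the same leading term and repeat. Only finitely many layers can carry a leading term and none is visited twice, so this terminates.

For (ii), suppose first that $\z\ne0$. A leading term forces $\mu|_\z$ into a finite set, so there is none for generic $[\mu]$. If $\z=0$, extend the leading term by zero to a coset of $P_\s\supseteq Q$. By Theorem~\ref{thm:fin}, it is a sum of restrictions of residues. These vanish unless $\Phi_{x,y}$ spans $\h^*$. Subtract their lifts, restricted to $[\mu]$, and repeat as before.
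\end{proof}

\subsection{Irreducible weight modules}

We use the classification of Futorny and Tsylke \cite{FT}: an irreducible weight module of nonzero level, with finite-dimensional weight spaces, is parabolically induced from a cuspidal module over a finite-dimensional Levi subalgebra. For an irreducible weight $\V$-module $M$, this means the following. For some $y\in\h_\QQ$, it is generated by an irreducible $\m$-module that is killed by the modes of negative degree and on which all root vectors of $\m$ act injectively.

\begin{proposition}\label{prop:mod}
The trace $t_M$ is a finite sum of restrictions of coherent traces of types $(jy,y)$, $j\in\ZZ$. The characters of inequivalent irreducible weight modules are linearly independent.
\end{proposition}

\begin{proof}
Clearly $t_M$ is $y$-positive. Let $e$ be a root vector of $\m$. The vectors on which $e$ is locally nilpotent form a proper submodule, so $e$ acts injectively on $M$. So does the opposite root vector, so $e$ is bijective between weight spaces. For $w\in U^0$, the operator
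\[
e^{-j}we^j=\sum_i\binom{-j}{i}(\ad e)^i(w)\,e^{-i}
\]
is polynomial in $j$, of degree bounded in terms of $w$ alone. Letting $e$ run over simple root vectors shows that $t_M(w)$ is polynomial on each coset of the root lattice of $\m$.

The weights of $M$ lie in one coset $(\mu_0,\Delta_0)+Q\times\ZZ$. The root lattice of $\m$ is spanned by a subset of a base of the affine root lattice $Q\times\ZZ$. So this coset meets each layer in at most one coset of the root lattice of $\m$. Extend $t_M$ polynomially to the layers that it meets, and by zero to the others. By Zariski density, the result $\tilde t$ is a coherent trace of type $(0,y)$.

Multiplying $\tilde t$ by $\ee^{2\pi\ii j(\Delta-\Delta_0)}$ gives a coherent trace of type $(jy,y)$. The average of these over $0\le j<m$, restricted to $[\mu_0]$, is $t_M$.

Finally, the nonzero weight spaces $M_{\mu,\Delta}$ of inequivalent irreducibles are inequivalent irreducible $\U^0$-modules. The $t_M$ are therefore independent, and Lemma~\ref{lem:det} applies.
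\end{proof}

\section{Standard characters and modularity}\label{sec:mod}

We can now define the standard characters and prove the three properties predicted for them.

\subsection{Standard characters}

Call $(x,y)$ a \emph{vertex} if $\Phi_{x,y}$ spans $\h^*$. The vertices form finitely many cosets of $\cw\times\cw$, and a single coset in type $A$. A \emph{standard character} is the character of the restriction, to a coset $[\mu]$, of a coherent trace $R$ whose type is a vertex.

These are distributions in the following sense. Fix $\tau$. A \emph{test function} is a family of holomorphic germs at the points $x+\tau y$, with $(x,y)$ a vertex, all but finitely many of them zero. A \emph{distribution} is a linear functional that depends on a finite jet at each point. The operators \eqref{eq:ops} act on distributions by holomorphic change of variables, so that
\[
\langle\Theta(\zeta/\tau),\varphi(\zeta)\rangle=\tau^r\langle\Theta(\zeta),\varphi(\tau\zeta)\rangle .
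\]

Normalise $\dd\zeta$ so that $\cw$ has covolume $1$. For $R=\Res_{x,y}(\gamma\otimes F)$, define
\begin{equation}\label{eq:Theta}
\langle\Theta_R(a;\zeta,\tau),\varphi\rangle=\int_{x+\tau y+\gamma}F(o(a);\zeta,\tau)\,\varphi(\zeta)\,\dd\zeta .
\end{equation}
By \eqref{eq:exp} and \eqref{eq:res}, $Z_R(a;\mu,\tau)$ converges and equals $\langle\Theta_R,\ee^{-2\pi\ii\mu(\zeta)}\rangle$. It is thus $\ee^{-2\pi\ii\mu(x+\tau y)}$ times a polynomial in $\mu$. So $\Theta_R$ depends only on $R$, and determines $R$ by Lemma~\ref{lem:det}. Poisson summation on $\tau y+\h_\RR$ identifies the standard character with a Dirac comb:
\begin{equation}\label{eq:ch}
\sum_{\mu'\in[\mu]}Z_R(a;\mu',\tau)\,\ee^{2\pi\ii\mu'(\zeta)}=\sum_{\xi\in\cw}\ee^{2\pi\ii\mu(\xi)}\,\theta^\xi\Theta_R=:\ch[R,\mu].
\end{equation}

\begin{proposition}\label{prop:indep}
Let $(x,y)$ run over the vertices, with $x$ taken modulo $\cw$. Let $R$ run over a basis of $\R_{x,y}$, and $[\mu]$ over $\h^*/Q$. The $\ch[R,\mu]$ are linearly independent, both as characters and as distributions.
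\end{proposition}

\begin{proof}
As distributions, different $[\mu]$ give different eigenvalues of the $\theta^\xi$ and different vertices give disjoint supports. As characters, different $[\mu]$ give disjoint supports and different vertices give polynomial multiples of different characters of $Q$. For a single vertex and coset, use the injectivity of $R\mapsto\Theta_R$ and the Zariski density of $[\mu]$.
\end{proof}

\subsection{Modularity of standard characters}

Change variables in \eqref{eq:Theta}. Since $\CC^\times$ is connected, $\tau\gamma$ is homologous to $\gamma$. It follows that $\Theta_R|\mS=\Theta_{R|\mS}$ and $\Theta_R|\mT=\Theta_{R|\mT}$, where
\begin{equation}\label{eq:finS}
\begin{aligned}
\Res_{x,y}(\gamma\otimes F_\lambda)|\mS&=\sum_{\lambda'}S^{\mathrm{KW}}_{\lambda\lambda'}\Res_{-y,x}(\gamma\otimes F_{\lambda'}),\\
\Res_{x,y}(\gamma\otimes F)|\mT&=\Res_{x+y,y}(\gamma\otimes F|\mT).
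\end{aligned}
\end{equation}
In the same way, $\theta^\xi$ and $\sigma^\xi$ act through their actions on $\A$, moving the vertex to $(x+\xi,y)$ and $(x,y-\xi)$, respectively. None of these moves changes $\Phi_{x,y}$. Direct substitution in \eqref{eq:ops} gives
\begin{equation}\label{eq:comm}
\begin{gathered}
\theta^\xi\sigma^{\xi'}=\ee^{-2\pi\ii k\kappa(\xi,\xi')}\sigma^{\xi'}\theta^\xi,\qquad
(\theta^\xi\Theta)|\mS=\sigma^{-\xi}(\Theta|\mS),\qquad(\sigma^\xi\Theta)|\mS=\theta^\xi(\Theta|\mS),\\
(\theta^\xi\Theta)|\mT=\theta^\xi(\Theta|\mT),\qquad(\sigma^\xi\Theta)|\mT=\ee^{\pi\ii k\kappa(\xi,\xi)}\sigma^\xi\theta^{-\xi}(\Theta|\mT).
\end{gathered}
\end{equation}
In particular, $\sigma^\xi\ch[R,\mu]=\ch[\sigma^\xi R,\mu+k\xi^*]$ is again standard.

\begin{theorem}\label{thm:mod}
Let $\g$ be simple and $k$ nonintegral admissible. For every vertex $(x,y)$, and all $R\in\R_{x,y}$, $\xi\in\cw$ and $[\mu]\in\h^*/Q$, we have the following identities of distributions:
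\begin{align}
\bigl(\sigma^\xi\ch[R,\mu]\bigr)\big|\mS&=\sum_{\xi'\in\cw}\int_{\h^*_\RR/Q}\ee^{-2\pi\ii\left(k\kappa(\xi,\xi')+\mu(\xi')+\mu'(\xi)\right)}\,\sigma^{\xi'}\ch[R|\mS,\mu']\,\dd[\mu'],\label{eq:S}\\
\bigl(\sigma^\xi\ch[R,\mu]\bigr)\big|\mT&=\ee^{2\pi\ii\left(k\kappa(\xi,\xi)/2+\mu(\xi)\right)}\,\sigma^\xi\ch[R|\mT,\mu].\label{eq:T}
\end{align}
Here, $\dd[\mu']$ is the Haar probability measure, and $R|\mS$ and $R|\mT$ are given by \eqref{eq:finS}. On the direct integral of the standard characters with real weights, these formulae define a unitary representation of $\SL$.
\end{theorem}

\begin{proof}
By \eqref{eq:ch} and \eqref{eq:comm}, the left-hand side of \eqref{eq:S} is
\[
\theta^\xi\sum_{\xi'}\ee^{-2\pi\ii\mu(\xi')}\sigma^{\xi'}\Theta_{R|\mS}=\sum_{\xi'}\ee^{-2\pi\ii(k\kappa(\xi,\xi')+\mu(\xi'))}\,\sigma^{\xi'}\theta^\xi\Theta_{R|\mS}.
\]
Fourier inversion of \eqref{eq:ch} gives $\theta^\xi\Theta_{R|\mS}=\int\ee^{-2\pi\ii\mu'(\xi)}\ch[R|\mS,\mu']\,\dd[\mu']$. Against a test function, all these sums are finite. This proves \eqref{eq:S}. Equation \eqref{eq:T} follows from \eqref{eq:comm} and $\theta^{-\xi}\ch[R,\mu]=\ee^{2\pi\ii\mu(\xi)}\ch[R,\mu]$.

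Choose inner products on the $H_{x,y}$ that depend only on $\Phi_{x,y}$. Give $\R_{x,y}$ the quotient norm from $H_{x,y}\otimes\A$. The four operators \eqref{eq:ops} act trivially on the first factor and unitarily on the second. They descend to bijections between the quotients, so they are unitary on the Hilbert sum of the $\R_{x,y}$ over all vertices. The standard characters with real weights are the spectral decomposition of this space under the $\theta^\xi$.
\end{proof}

\subsection{Modularity of atypical characters}

It remains to expand the character of an arbitrary irreducible. We do this by moving contours.

Let $\mathfrak a$ be a real vector space of dimension $r$, with lattices $\Lambda\subseteq\Gamma$ of full rank. Let $\Lambda$ act on $Y=(\mathfrak a/\Gamma)\times\mathfrak a$ by translations $\xi_*$ of the second factor. Consider a locally finite, $\Lambda$-stable family of subsets $Z_1\times Z_2$. Here, $Z_1$ is a coset of a connected subtorus of codimension $1$ and $Z_2$ is a parallel affine hyperplane. Locally, this is a complex hyperplane arrangement. Let $X$ be its complement and $\mathcal L$ a local system pulled back from $\mathfrak a/\Gamma$. A homology class of $X$ is \emph{local} if it is supported in a small ball of $Y$.

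\begin{lemma}\label{lem:cycles}
Every class in $H_r(X;\mathcal L)$ becomes a finite sum of local classes after applying a suitable product of operators $1-\xi_*$, with $\xi\in\Lambda\setminus\{0\}$.
\end{lemma}

\begin{proof}
We induct on $r$ and on the number of $\Lambda$-orbits in the family, which is finite as $Y/\Lambda$ is compact. The case $r=0$ is trivial. If $r>0$ and the family is empty, then $\xi_*$ acts as the identity.

Otherwise, delete one orbit to obtain a complement $X'\supset X$. Then $X''=X'\setminus X$ is a disjoint union of translates of a space of the same kind, with $r$ replaced by $r-1$. The Gysin sequence
\[
H_{r-1}(X'';\mathcal L)\longrightarrow H_r(X;\mathcal L)\longrightarrow H_r(X';\mathcal L)
\]
is exact. By induction, we may assume that the image of our class is a sum of local classes. These lift to local classes of $X$, because deleting a hyperplane from an arrangement induces a surjection on the homology of the complement \cite{OT}. The difference comes from finitely many components of $X''$. By induction on $r$, a further product of operators turns it into a sum of tubes over local classes, and these are local.
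\end{proof}

Fix a finite-index sublattice $\Lambda\subseteq\cw$ such that $\sigma^\xi$ is trivial on $\A$ and $k\xi^*\in Q$, for all $\xi\in\Lambda$. It exists because $k$ is rational and spectral flow acts on $\A$ by signed permutations. On characters, spectral flow is
\begin{equation}\label{eq:sfZ}
(\sigma^\xi Z)(a;\mu,\tau)=q^{\mu(\xi)-k\kappa(\xi,\xi)/2}\,Z(a;\mu-k\xi^*,\tau).
\end{equation}

\begin{theorem}\label{thm:res}
Let $M$ be an irreducible weight $\V$-module. Then $Z_M$ converges. Moreover, there are nonzero $\xi_1,\dots,\xi_N\in\Lambda$ and finitely many standard characters such that
\begin{equation}\label{eq:resol}
\prod_{i=1}^N(1-\sigma^{\xi_i})\,Z_M=\sum_j\ch[R_j,\mu_j].
\end{equation}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:mod} and Theorem~\ref{thm:class}, we may replace $t_M$ by the restriction $t$ of some $\Res_{x,y}(\gamma\otimes F_\lambda)$ to a coset $[\mu_0]$.

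Writing $\zeta=x'+\tau y'$ identifies $\h/\cw$ with $Y=(\h_\RR/\cw)\times\h_\RR$. The complement of the walls becomes a space $X$ as above, independent of $\tau$. For $\mu\in[\mu_0]$, the form $F_\lambda(o(a))\ee^{-2\pi\ii\mu(\zeta)}\dd\zeta$ is closed. It has monodromy $\ee^{2\pi\ii(\lambda-\mu_0)(\xi)}$ along $\xi\in\cw$. Integrating it over a twisted cycle $\Sigma\in H_r(X;\mathcal L)$ gives a function $I(\Sigma)$ of $(a;\mu,\tau)$.

Since $\sigma^\xi F_\lambda=F_\lambda$ for $\xi\in\Lambda$, a change of variables and \eqref{eq:sfZ} give $I(\xi_*\Sigma)=\sigma^{-\xi}I(\Sigma)$. A local class of degree $r$ vanishes unless it sits at a vertex. In that case, its integral is a standard character, by \eqref{eq:Theta}.

Finally, $t$ vanishes unless $(\lambda-\mu_0)|_\z\in Q|_\z$. If this holds, then the form is periodic under $\z\cap\cw$, and integrating over $\z_\RR/(\z\cap\cw)$ selects the layers with the right value of $\mu|_\z$. By \eqref{eq:exp} and \eqref{eq:res}, $Z_t$ is then a constant multiple of $I(\Sigma)$, where
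\begin{equation}\label{eq:cycle}
\Sigma=(x+\tau y+\gamma)\times\z_\RR/(\z\cap\cw).
\end{equation}
This proves convergence, and Lemma~\ref{lem:cycles} gives \eqref{eq:resol}.
\end{proof}

As in \cite[\S5.4]{KRW}, solving \eqref{eq:resol} requires a choice of completion. Choose a real linear form $\psi$ that is nonzero on $\cw\setminus\{0\}$. Expand each $(1-\sigma^{\xi_i})^{-1}$ as a geometric series in whichever of $\sigma^{\pm\xi_i}$ has $\psi(\pm\xi_i)>0$. This gives a locally finite sum of standard characters, hence a distribution
\[
\ch_\psi[M]=\prod_i(1-\sigma^{\xi_i})^{-1}\sum_j\ch[R_j,\mu_j].
\]
It does not depend on the choice of \eqref{eq:resol}, as one sees by cross-multiplying and using Proposition~\ref{prop:indep}. If $k<0$, the exponents in \eqref{eq:sfZ} grow quadratically with $\xi$. The sum then also converges to $Z_M$ as a formal series in $q$, at every weight.

\begin{corollary}\label{cor:atyp}
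The distributions $\ch_\psi[M]$ of inequivalent irreducible weight modules are linearly independent, and
\[
\ch_\psi[M]\big|\mS=\sum_j\sum_{\xi'\in\cw}\int_{\h^*_\RR/Q}\frac{\ee^{-2\pi\ii\mu_j(\xi')}}{\prod_i\bigl(1-\ee^{-2\pi\ii\mu'(\xi_i)}\bigr)}\,\sigma^{\xi'}\ch[R_j|\mS,\mu']\,\dd[\mu'],
\]
with the denominators expanded in the direction chosen by $\psi$.
\end{corollary}

\begin{proof}
The formula is \eqref{eq:S} applied term by term, since $k\kappa(\Lambda,\cw)\subseteq\ZZ$. A linear relation among the $\ch_\psi[M]$ would give a combination of the $Z_M$ that is killed by a nonzero Laurent polynomial in spectral flow. By Proposition~\ref{prop:mod}, it thus suffices to show that spectral flow permutes the irreducibles freely.

Suppose that $\sigma^\xi(M)\cong M$ with $\xi\ne0$. Then $t_M$ is $(y+j\xi)$-positive for all $j\in\ZZ$. Choose a long root $\alpha$ with $\alpha(\xi)\ne0$. Each $e^{\pm\alpha}_n$ has negative degree for some $j$, so it acts locally nilpotently. But then $M$ is integrable over a copy of $\widehat{\fsl}_2$ at level $k$, contradicting $k\notin\ZZ$.
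\end{proof}

\section{The \texorpdfstring{$\fsl_3$}{sl3} minimal models}\label{sec:sl3}

We finish by specialising to $\g=\fsl_3$ and $k+3=\frac uv$, with $u\ge3$ and $v\ge2$ coprime. All vertices are translates of $(0,0)$. The standard characters are therefore the $\sigma^\xi\ch[R,\mu]$ with $R\in\R=\R_{0,0}$. The Weyl group $W=S_3$ acts on $\A$, commuting with $\SL$. Let $\mathrm{sgn}$ and $\mathrm{refl}$ denote its sign and reflection representations.

\begin{corollary}\label{cor:sl3}
As a representation of $\SL$,
\[
\R\cong\Hom_W(\mathrm{sgn},\A)^{\oplus2}\oplus\Hom_W(\mathrm{refl},\A),\qquad\dim\R=\tfrac16(u-1)(u-2)(v-1)(2v-1).
\]
Theorem~\ref{thm:res} fails if $\R$ is replaced by any proper subspace.
\end{corollary}

\begin{proof}
The space $H=H_{0,0}$ has dimension $2$ and the $H^\alpha$ are three distinct lines. Hence, $H\boxtimes E$ is $0$ for the trivial representation and $H$ for $\mathrm{sgn}$. For $\mathrm{refl}$, the three lines $H^\alpha\otimes E^\alpha$ are independent, so $H\boxtimes E$ has dimension $1$. Theorem~\ref{thm:class} now gives the isomorphism.

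Put $n=\frac12(u-1)(u-2)$. The $nv^2$ admissible weights are listed in \cite[\S4]{KRW}. Of these, $n$ have finite-dimensional top spaces and give trivial representations of $W$. Another $3n(v-1)$ have exactly one integral positive root of $\fsl_3$. They give $n(v-1)$ copies of the permutation representation on three points. The remaining $n(v-1)(v-2)$ give $n'=\frac16n(v-1)(v-2)$ copies of the regular representation. So
\[
\dim\R=2n'+\bigl(n(v-1)+2n'\bigr)=n(v-1)+4n',
\]
which is the stated value.

The tubes $\gamma$ around the $\ker\alpha$ span $H$. Given $\alpha$, take the compact tori $\tau y+\h_\RR/\cw$, with $y$ in each of the four alcoves at $0$ that have a side on $\ker\alpha$. Two applications of Cauchy's theorem show that their alternating sum is homologous to $\pm\gamma$. Put $R=\Res_{0,0}(\gamma\otimes F_\lambda)$. It follows that $\ch[R,\lambda]$ is a signed sum of four highest-weight characters, one for each alcove. By Proposition~\ref{prop:indep}, any subspace that suffices for Theorem~\ref{thm:res} contains $R$. These $R$ span $\R$.
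\end{proof}

For generic $[\mu]$, the relaxed modules classified in \cite{KRW} provide $n(v-1)$ independent standard characters. These are all of them exactly when $v=2$, the case studied in \cite{KRW,FRR}. For $v\ge3$, there are $4n'$ more, coming from the admissible weights attached to the principal nilpotent orbit. They are not spanned by characters of modules with finite-dimensional weight spaces and these generic weights. Nevertheless, their S-matrix is given by the same formulae \eqref{eq:finS} and \eqref{eq:S}.

For $(u,v)=(3,2)$, the space $\R$ is one-dimensional and $\Theta_R(1)$ is proportional to $\eta(\tau)^{-4}\delta(\zeta)$ \cite[\S5.3]{KRW}. Hence, $R|\mS=-R$, and \eqref{eq:S} has the kernel
\[
-\ee^{2\pi\ii\left(3\kappa(\xi,\xi')/2-\mu(\xi')-\mu'(\xi)\right)}.
\]
This is the S-matrix of \cite{KRW}, apart from the sign, which is absorbed there into the transformation of the variable conjugate to the level.

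\end{document}
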